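# The sandpile identity on a rectangle: its scaling limit and the size of the central square

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the identity element of the sandpile group on rectangles of every aspect ratio. The limit is an explicit piecewise constant function, built from an Apollonian circle packing and the real root $\rho$ of $\rho(\rho+1)(2\rho+1)=2$. We deduce two site-by-site results. The central square of 2's in the $N\times N$ identity has side $(1-\rho+o(1))N$, where $1-\rho=0.41684\ldots$. A macroscopic band of 2's crosses a rectangle exactly when its aspect ratio exceeds $1.36279\ldots$.

## 1. Introduction

Let $\Lambda=\{1,\dots,M\}\times\{1,\dots,N\}$, and let $\Delta u(z)=\sum_{z'\sim z}(u(z')-u(z))$ be the Laplacian of $\mathbb Z^2$. Let $\eta:\Lambda\to\mathbb Z$ satisfy $\eta\le3$. A nonempty set $F\subseteq\Lambda$ is *forbidden* for $\eta$ if $\eta(z)<\deg_F(z)$ for all $z\in F$, where $\deg_F$ counts neighbours in $F$. The configuration $\eta$ is *recurrent* if it has no forbidden set.

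The recurrent configurations form the sandpile group [Dh, HL]. Its *identity* $e$ is the unique recurrent configuration of the form
$$e=\Delta u\ \text{ on }\Lambda,\qquad u:\mathbb Z^2\to\mathbb Z,\qquad u=0\ \text{ off }\Lambda .$$

The symmetric recurrent configurations are counted by domino tilings of rectangles and Möbius bands [FM], and Perkinson [Pe] recently gave a bijective proof of the resulting tiling formula. The best-known symmetric configuration is $e$ itself. Since Creutz [Cr], simulations have shown a central square of 2's surrounded by a fractal, and explaining this picture is a long-standing problem [DR, HL, CPS].

### Previous results

- Kaiser [Ka] proved in December 2026 that for large even $N$, the $N\times N$ identity contains a central square of 2's of side at least $cN$, for an unspecified $c>0$.
- Le Borgne and Rossin [LR] proved that long rectangles have a central band of 2's, for aspect ratios beyond $(2+3\sqrt2)/4\approx1.56$.
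- The method of Pegden and Smart [PS1, PS2] characterizes sandpile scaling limits implicitly, by a nonlinear PDE that Levine, Pegden and Smart [LPS2] identified. In [PS2] the PDE is solved on the square for a different problem, with $\Delta u\le2$ in place of $\Delta u\le3$. Melchionna [Me] treated the identity on special ellipses, where the limit is constant.
- Sportiello [Sp] announced an explicit description of the limit on the square in a 2015 talk. To my knowledge no proof has appeared. I have not been able to compare his description with the one below.

### New results

Let $\rho=0.583156\ldots$ be the real root of $\rho(\rho+1)(2\rho+1)=2$, and put
$$\tau=\frac{1+2\rho-\rho^2}{1+\rho^2}=1.36279\ldots$$
For $\lambda\ge1$ let $R=[-\lambda,\lambda]\times[-1,1]$, and define
$$a_\pm=\frac{(1-\rho)(\lambda+1)}2\pm\frac{(1+\rho)(\lambda-1)}{2\rho},\qquad
K=\begin{cases}[-a_+,a_+]\times[-a_-,a_-]&\lambda\le\tau,\\ [\tau-\lambda,\lambda-\tau]\times[-1,1]&\lambda>\tau.\end{cases}$$
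The number $a_-$ decreases from $1-\rho$ to $0$ as $\lambda$ goes from $1$ to $\tau$.

For each $k\in\mathbb Z$, take the Apollonian packing generated by the lines $\operatorname{Im}w=k$ and $\operatorname{Im}w=k+1$ and the circle of diameter 1 centred at $(k+\frac12)i$. Let $\mathcal B$ be the set of all circles in these packings. To a circle $C$ with centre $w$ and radius $r$ attach the matrix
$$A_C=\begin{pmatrix}r+\operatorname{Im}w&-\operatorname{Re}w\\-\operatorname{Re}w&r-\operatorname{Im}w\end{pmatrix}.$$

Let $N\to\infty$ with $M/N\to\lambda$. Put $n=(N+1)/2$, and place the site $(j,k)$ at the point $\big(\lambda(\frac{2j}{M+1}-1),\frac{2k}{N+1}-1\big)$ of $R$.

**Theorem 1.** *Let $U$ be the function constructed in Section 3. Then $n^{-2}u\to U$ uniformly, and $e\to\Delta U$ weak-$*$ in $L^\infty(R)$.*

*Up to a null set, $R$ is the disjoint union of $K$ and countably many explicit open triangles. In the interior of $K$ we have $\Delta U=2$. On each triangle, $U$ is quadratic with Hessian $I+A_C$ for some $C\in\mathcal B$, so that $\Delta U=2+\operatorname{diam}C>2$.*

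**Theorem 2.**

*(a) Let $M=N$. For even $N$, let $r_N$ be the side of the largest centred square on which $e\equiv2$. For odd $N$, require instead that on the square $e$ is $0$ at the centre, $1$ on the rest of the middle row and column, and $2$ elsewhere. Then*
$$r_N/N\to1-\rho=0.41684\ldots$$

*(b) If $M/N\to\lambda\ge1$, the widest centred block of full columns on which $e\equiv2$ has width $\big((\lambda-\tau)_++o(1)\big)N$.*

**Corollary 3.** *On the $N\times N$ square, the mean height of $e$ tends to*
$$\tfrac32(1+\rho)-\frac1{14(1+\rho)}=2.32961\ldots,$$
*and the central value of $-u/N^2$ tends to $(1+\rho^2)/8=0.167508\ldots$.*

The central value of $-u$ is the "filling number" that was tabulated in [CPS] and fitted there by $N^2/6$.

### Method

We build the graph of $\nabla U$ as a surface in $\mathbb C^2$, by repeatedly subdividing two kinds of polygonal paths. The rule for *hexagons* reformulates the Apollonian triangles of [LPS1]. Attaching Gaussian integer vectors to tangencies goes back to [St, LPS2].

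The rule for *bridges* is the main new ingredient. It allows the surface to be joined to a mirror image, and it produces the cubic. Every triangle we create is automatically positively oriented, so Stokes' theorem shows that the triangles tile the region.

## 2. Two tools

Write $\partial F$ for the outer vertex boundary of $F$. The following comparison principle is standard.

**Lemma 4.** *Let $F\subseteq\Lambda$. If $\psi$ is integer valued, $\Delta\psi\le3$ on $F$, and $\psi\ge u$ on $\partial F$, then $\psi\ge u$ on $F$.*

*Proof.* Otherwise let $S\subseteq F$ be the set where $u-\psi$ attains its positive maximum. For $z\in S$ we have $\Delta(u-\psi)(z)\le\deg_S(z)-4$, so $e(z)<\deg_S(z)$. Thus $S$ is forbidden for $e$, a contradiction. ∎

Put $T(x)=x(x+1)/2$ and $Q(x,y)=T(x)+T(y)$, so that $\Delta Q=2$. We often use Lemma 4 to compare $u-Q$ with functions whose Laplacian is at most 1.

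A symmetric matrix $A$ is *integer superharmonic* if some $g:\mathbb Z^2\to\mathbb Z$ satisfies $\Delta g\le1$ and $g(x)=\frac12x^{\mathsf T}Ax+o(|x|^2)$. We use one deep result, stated here in rotated and rescaled coordinates.

**Theorem** ([LPS2, Theorem 1.1]). *$A$ is integer superharmonic if and only if $\operatorname{tr}A\le0$ or $A\le A_C$ for some $C\in\mathcal B$.*

We have $A_{C'}\le A_C$ exactly when the disc of $C'$ lies in the disc of $C$. The discs of $\mathcal B$ have disjoint interiors, and these interiors miss $0$ and $-i$. Hence:

$(*)$ *If $A$ is $0$, or $\operatorname{diag}(-1,1)$, or $A_C$ with $C\in\mathcal B$, then $A$ is integer superharmonic, but $A+\varepsilon I$ is not for any $\varepsilon>0$.*

## 3. Construction of the limit

### 3.1. Planes and tiles

Give $\mathbb R^4$ coordinates $(x,y;p_1,p_2)$, where $p$ will be $\nabla U$. Identify it with $\mathbb C^2$ by
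$$z=x+iy,\qquad \zeta=(y-p_2)+i(x-p_1).$$
For a circle $C$ with centre $w$ and radius $r>0$, the graph of the linear map $I+A_C$ is the real plane
$$L_C=\{\zeta=\bar wz-ir\bar z\}.$$
To the line $\operatorname{Im}w=1$ we attach the plane
$$L_\infty=\{x=0,\ p_2=0\}=\operatorname{span}_{\mathbb R}\{(i,1),(0,i)\}.$$

For $X,Y\in\mathbb C^2$ put $\det(X,Y)=X_1Y_2-X_2Y_1$ and $\kappa(X,Y)=\operatorname{Im}(\bar X_1Y_1)$. We need two facts.

**(P1)** If $X,Y\in L_C$, then $\det(X,Y)=-2r\,\kappa(X,Y)$. Conversely, if $\det(X,Y)=-1$ and $\kappa(X,Y)>0$, then $X$ and $Y$ span $L_C$ for a circle of diameter $1/\kappa(X,Y)$.

Indeed, any real plane that is a graph over $z$ has the form $\zeta=\bar wz-ir\bar z$ with $w,r\in\mathbb C$, and substitution gives $\det=-2r\kappa$.

**(P2)** If $0\ne Z\in L_C$ and $iZ\in L_{C'}$, then $C$ and $C'$ are externally tangent at $\overline{Z_2/Z_1}$. One of the two may be the line $\operatorname{Im}w=1$.

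Indeed, on $L_C$ we have $\overline{\zeta/z}=w+irz/\bar z$. Multiplication by $i$ preserves the left side and reverses the sign of $z/\bar z$. If instead $Z\in L_\infty$, then $\overline{Z_2/Z_1}$ has imaginary part 1. It is the top point of $C'$, because $iZ_1$ is real.

Call $(X,Y)$ *admissible* if $\det(X,Y)=-1$ and its real span is either $L_\infty$ or $L_C$, with $C\in\mathcal B$ in the strip $0\le\operatorname{Im}w\le1$. For an admissible pair we make two definitions.

- An *arc of type $(X,Y)$* is a path with two successive edges $aX,bY$, where $a,b\in\mathbb R$.
- A *tile of size $\gamma\in\mathbb R$* is an oriented triangle with successive edges $\gamma X,\ \gamma Y,\ -\gamma(X+Y)$.

A tile is *exceptional* if it is parallel to $L_\infty$. Any other tile projects to a triangle in the $z$-plane of signed area $\gamma^2\kappa(X,Y)/2\ge0$. This holds for both signs of $\gamma$, so we never need to track signs.

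We treat paths as 1-chains, so that retraced segments cancel.

**Lemma 5.**

*(i) Suppose an arc of type $(X,Y)$ has the same endpoints as a path made of an arc of type $(X,X+Y)$ followed by an arc of type $(X+Y,Y)$. We say that it* splits *into these arcs. Then the arc minus the path is the boundary of a tile, whose size is the sum of the two coefficients of $X+Y$.*

*(ii) Suppose $E_1+E_2+E_3=0$, and arcs of types $(E_1,-E_2)$, $(E_2,-E_3)$, $(E_3,-E_1)$ form a closed loop in this order. Then the loop is minus the boundary of a tile.*

*Proof.* In (i), cancellation leaves the edges $\gamma X,\gamma Y,-\gamma(X+Y)$. In (ii), it leaves three edges parallel to $E_1,E_2,E_3$. Since they close up, they equal $\delta E_1,\delta E_2,\delta E_3$ for a single real $\delta$. The reversed loop has successive edges $-\delta E_2,-\delta E_1$, and $(E_2,E_1)$ is admissible. ∎

### 3.2. Hexagons and bridges

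A **hexagon** with size $\gamma\in\mathbb R$ and frame $(\xi_1,\xi_2,\xi_3)$ is a closed path with edges
$$\gamma\xi_1,\ i\gamma\xi_1,\ \gamma\xi_2,\ i\gamma\xi_2,\ \gamma\xi_3,\ i\gamma\xi_3 .$$
We require that $\sum\xi_j=0$, that each pair $(i\xi_j,\xi_{j+1})$ is admissible (indices mod 3), and that $\omega:=\kappa(\xi_1,\xi_2)>0$. A hexagon consists of three arcs. Its *$j$th joint* is the vertex between $\gamma\xi_j$ and $i\gamma\xi_j$.

Let $f,g\in\mathbb Z_{\ge0}^2$ with $\det(f,g)=1$, and let $s,t\in\mathbb R$. A **bridge** $B(f,g;s,t)$ is a path with the four edges
$$a(-if),\qquad b(f-ig),\qquad c(g+if),\qquad d(ig),$$
where
$$(a,b,c,d)=s\,(1-\rho,\ \rho,\ 1,\ 1+\rho)+t\,(1+\rho,\ 1,\ \rho,\ 1-\rho).\tag{1}$$
Its *joint* is its middle vertex. Its total displacement is
$$(1+i)\,s\,(\rho f+g)+(1-i)\,t\,(f+\rho g).\tag{2}$$

A bridge consists of two arcs. Indeed, the pair $(-if,f-ig)$ has $\det=-1$ and $\kappa=f_1^2>0$. Its circle therefore has diameter $1/f_1^2$ and bottom point $f_2/f_1$. This is a Ford circle, and so it belongs to $\mathcal B$. In the same way $(g+if,ig)$ spans the plane of the Ford circle at $g_2/g_1$, or spans $L_\infty$ if $g=(0,1)$.

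We call hexagons and bridges *cells*.

### 3.3. Subdivision

Put
$$\ell=\frac1{3+2\rho},\qquad \mu=1-\rho-\ell=0.1768\ldots,\qquad \nu=1-2\ell=0.5199\ldots$$
These numbers satisfy
$$\mu+\ell=1-\rho,\quad \rho\mu+2\ell=\rho,\quad \nu+2\ell=1,\quad (2+\rho)\nu+\ell=1+\rho,\quad \mu+\rho\nu=2\ell.\tag{3}$$
The second identity is equivalent to the cubic defining $\rho$. The others follow from the definitions.

Each cell has three *children*.

- **Hexagon rule.** The $j$th child is the hexagon of size $\gamma/3$ and frame $(\xi_{j-1}-i\xi_j,\ \xi_j,\ \xi_{j+1}+i\xi_j)$. Its second joint is placed at the parent's $j$th joint.
- **Bridge rule.** Put $h=f+g$. The first child is $B(f,h;\mu s,\nu t)$, starting where the parent starts. The second is $B(h,g;\nu s,\mu t)$, starting where the first ends. The third is the hexagon of size $\ell(s+t)$ and frame $(f-ig,\ g+ih,\ -h-if)$, with its first joint at the parent's joint.

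**Lemma 6.** *The children of a cell are cells. As a chain, a cell is the sum of its children and the boundaries of three tiles.*

*Proof.* **Hexagons.** Write $X=i\xi_j$ and $Y=\xi_{j+1}$. Child $j$ has an arc of type $(X,X+Y)$, and child $j+1$ has an arc of type $(X+Y,Y)$. Since
$$\tfrac\gamma3\big(X+2(X+Y)+Y\big)=\gamma X+\gamma Y,$$
the parent's arc of type $(X,Y)$ splits into these two. Lemma 5(i) gives three tiles.

Put $\eta_j=\xi_j-i\xi_{j+1}$. The remaining edges of child $j$ are $-\frac\gamma3\eta_j$ and $\frac\gamma3\eta_{j-1}$, and they lead from one splitting point to the previous one. These six edges cancel in pairs.

It remains to check that the children are hexagons. Child $j$ has $\omega$ increased by $|(\xi_j)_1|^2$. We have $\det(-\eta_j,\eta_{j-1})=-1$. Writing $\kappa_j=\kappa(i\xi_j,\xi_{j+1})\ge0$ and expanding gives
$$\kappa(-\eta_j,\eta_{j-1})=\kappa_1+\kappa_2+\kappa_3+2\omega>0.$$
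The $\eta_j$ sum to zero, so by (P1) they span a plane $L_C$.

By (P2), the three circles of the parent are mutually tangent at distinct points. Also $C$ is tangent to all three, because $i\eta_j=i\xi_j+\xi_{j+1}$. An Apollonian packing contains both circles tangent to three of its mutually tangent members. So $C$ belongs to the packing of the strip, and $(-\eta_j,\eta_{j-1})$ is admissible.

**Bridges.** By (3),
$$\mu(\rho f+h)+\nu(\rho h+g)=\rho f+g,\qquad \nu(f+\rho h)+\mu(h+\rho g)=f+\rho g .$$
So by (2), the second child ends where the parent ends.

Let $\gamma=\ell(s+t)$, and let subscripts 1 and 2 denote the coefficients (1) of the two child bridges. By (3),
$$a=a_1+b_1+\gamma,\qquad b=b_1+2\gamma,\qquad c=c_2+2\gamma,\qquad d=c_2+d_2+\gamma .$$
The first two equations say that the parent's first arc splits into the first arc of the first child and the hexagon's arc of type $(f-ih,f-ig)$. The last two say that the parent's second arc splits into the hexagon's arc of type $(g+if,g+ih)$ and the second arc of the second child.

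The three remaining arcs therefore form a closed loop. It has the form in Lemma 5(ii), with
$$E_1=h+if,\qquad E_2=-ih,\qquad E_3=ig-h.$$
This gives the three tiles.

Each of the hexagon's three pairs has the same span and determinant as a pair of one of the child bridges, so it is admissible. Finally, the hexagon has $\omega=f_1^2+f_1g_1+g_1^2>0$. ∎

**Lemma 7.** *Start with one cell and subdivide repeatedly. The sum of the squared lengths of the cells in generation $k$ is $O(0.95^k)$. All cells and tiles lie in a bounded set, and the tiles have finite total area in $\mathbb R^4$.*

*Proof.* Give a hexagon the energy $\gamma^2S$, where $S=\sum|\xi_j|^2$. Give a bridge the energy $D(s^2+t^2)(|f|^2+|g|^2)$, where $D$ is a large constant. Squared length is at most a constant times energy.

The children of a hexagon have total energy
$$\frac{\gamma^2}9\Big(5S+2\sum_j\operatorname{Re}\langle\xi_{j+1}-\xi_{j-1},\,i\xi_j\rangle\Big)\le\frac{5+2\sqrt3}9\,\gamma^2S\le0.95\,\gamma^2S .$$
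Here we used Cauchy–Schwarz and $\sum|\xi_{j+1}-\xi_{j-1}|^2=3S$.

The two bridge children of a bridge carry at most the fraction $3(\mu^2+\nu^2)<0.91$ of its energy. Its hexagon child carries at most the fraction $0.04$ if $D$ is large. This proves the first claim.

The other claims follow because each child meets its parent, and each tile has diameter at most a constant times the square root of the energy of the cell that produces it. ∎

### 3.4. Joining a bridge to a mirror image

Let $\sigma(z,\zeta)=(i\bar z,i\bar\zeta)$. This map exchanges $x$ with $y$ and $p_1$ with $p_2$. It sends $L_C$ to $L_{\bar C}$.

Let $B=B(f,g;s,t)$ start at $Z_0$, and let $B'=B(f,g;s,-t)$ start at $\sigma Z_0$. Let $\mathcal T$ consist of all tiles descended from $B$, together with the $\sigma$-images of those descended from $B'$. Reverse the orientation of the latter, so that their projections are again positively oriented.

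**Lemma 8.** *For every smooth 1-form $\theta$ on $\mathbb R^4$,*
$$\int_{B-\sigma B'}\theta=\sum_{P\in\mathcal T}\int_Pd\theta .$$

*Proof.* Apply Lemma 6 for $k$ generations. Then $B-\sigma B'$ is a sum of tile boundaries, hexagons of generation $k$ (some of them mirrored), and the difference of two paths of $2^k$ bridges each.

Corresponding descendants of $B$ and $B'$ have the same $f,g,s$ and opposite $t$. The map $\sigma$ fixes the first term of (2) and negates the second. So corresponding bridges in the two paths have the same endpoints, and the difference of the paths is a sum of $2^k$ closed octagons.

In a bounded set, the integral of $\theta$ around a closed polygon is $O(\text{length}^2)$. By Lemma 7, the hexagons and octagons contribute $O(0.95^k)$ in total, and the sum over tiles converges absolutely. ∎

### 3.5. The function $U$

First let $1\le\lambda\le\tau$. Choose
$$f=(1,0),\qquad g=(0,1),\qquad s=\frac{\lambda+1}2,\qquad t=-\frac{\lambda-1}{2\rho},\qquad Z_0=(a_+,a_-;a_+,a_-).$$
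Put $b=\rho s+t$ and $b'=\rho s-t$. In the coordinates $(x,y;p_1,p_2)$, the two paths are
$$\begin{aligned}B:&\quad Z_0\to(a_+,0;a_+,0)\to(\lambda,0;\lambda+b,0)\to(\lambda,1;\lambda+b,0)\to(\lambda,1;0,0),\\ \sigma B':&\quad Z_0\to(0,a_-;0,a_-)\to(0,1;0,1+b')\to(\lambda,1;0,1+b')\to(\lambda,1;0,0).\end{aligned}$$

Add to $\mathcal T$ the positively oriented rectangle
$$\{(x,y;x,y):0\le x\le a_+,\ 0\le y\le a_-\}.$$
Its boundary cancels the first edges of both paths. The total boundary now projects to the counterclockwise boundary of $[0,\lambda]\times[0,1]$, and it lies in the four planes
$$\{y=0,p_2=0\},\quad\{x=\lambda,p_2=0\},\quad\{y=1,p_1=0\},\quad\{x=0,p_1=0\}.\tag{4}$$
Exceptional tiles arise only by repeatedly splitting the second arc of $B$ or of $B'$. So they, or their mirror images, lie in the second or third plane of (4).

Now let $\lambda>\tau$. Take the family for $\lambda=\tau$, which has $a_-=0$ and $b'=1$. Translate it by $\lambda-\tau$ in $x$, keeping $y$ and $p$ fixed, and add the rectangle
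$$\{(x,y;0,2y):0\le x\le\lambda-\tau,\ 0\le y\le1\}.$$
Its right side cancels the left side of the translated boundary. The statements about (4) then hold again.

Finally, add the images of the family under $(x,p_1)\mapsto(-x,-p_1)$, under $(y,p_2)\mapsto(-y,-p_2)$, and under their composition. Reverse orientation with each reflection. The boundary segments over the axes cancel, and $\mathcal B$ is invariant under the induced reflections.

We obtain a bounded family $\mathcal S$ of polygons with finite total area, and a chain $\Gamma$ projecting to $\partial R$, such that
$$\sum_{P\in\mathcal S}\int_Pd\theta=\int_\Gamma\theta\qquad\text{for every smooth 1-form }\theta.\tag{5}$$
The chain $\Gamma$ and the exceptional tiles lie in the *side planes* $\{x=\pm\lambda,p_2=0\}$ and $\{y=\pm1,p_1=0\}$.

Every other nondegenerate polygon $P$ is the positively oriented graph of an affine map $G_P$ over an open polygon $\Omega_P$. The matrix $DG_P-I$ is $A_C$ with $C\in\mathcal B$ if $P$ is a tile. It is $0$ or $\operatorname{diag}(-1,1)$ for the rectangles, whose projections make up $K$.

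**Proposition 9.** *The sets $\Omega_P$ are disjoint and cover $R$ up to a null set. There is a Lipschitz function $U$, vanishing outside the interior of $R$, with $\nabla U=G_P$ on each $\Omega_P$. In the interior of $R$, the distributional Hessian of $U$ is the function equal to $DG_P$ on each $\Omega_P$.*

*Proof.* Let $\varphi(x,y)$ be a test function on $\mathbb R^2$. Taking $\theta=\varphi\,dy$ in (5) gives $\sum_P\int_{\Omega_P}\varphi_x=\int_R\varphi_x$. On a bounded set, $\varphi_x$ can be any smooth function. Hence $\sum_P\mathbf 1_{\Omega_P}=\mathbf 1_R$ almost everywhere, which is the first claim.

Let $G=\sum_P\mathbf 1_{\Omega_P}G_P$. This field is bounded because $\mathcal S$ is. Take $\theta=\varphi\,(p_1dx+p_2dy)$. The form $p_1dx+p_2dy$ vanishes on the side planes. It is closed on each graph, since $DG_P$ is symmetric. So (5) gives
$$\int(\varphi_xG_2-\varphi_yG_1)=0.$$
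Thus $G$ is curl free on all of $\mathbb R^2$, and $G=\nabla U$ for a Lipschitz function $U$. It is constant outside $R$, and we take that constant to be zero.

Now let $\varphi$ be supported in the interior of $R$, and take $\theta=\varphi p_j\,dy$. Then (5) gives
$$\int\varphi_xG_j=-\sum_P\int_{\Omega_P}\varphi\,\partial_x(G_P)_j .$$
The piecewise derivative is integrable because $\mathcal S$ has finite area. The form $\varphi p_j\,dx$ gives the $y$-derivatives in the same way. ∎

## 4. Convergence

This section follows the method of [PS1].

**Proof of Theorem 1.** The description of $U$ is Proposition 9, so it remains to prove convergence. Pass to any subsequence along which $e$ converges weak-$*$ to some $\bar e$.

Expand $e$ in the discrete sine basis, indexed by $(j,k)$. By Parseval's identity its coefficients are bounded in $\ell^2$, and each of them converges. The eigenvalues of $-n^2\Delta$ converge to the Dirichlet eigenvalues of $R$ and are at least $c(j^2+k^2)$. Since $\sum(j^2+k^2)^{-2}<\infty$, Cauchy–Schwarz shows that $n^{-2}u$ converges uniformly. The limit $\bar U$ is continuous, vanishes on $\partial R$, and satisfies $\Delta\bar U=\bar e$. It suffices to show that $\bar U=U$.

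Both functions have bounded Laplacian, so both lie in $W^{2,p}_{\rm loc}$ for every finite $p$. We use Bony's maximum principle [Bo] in the following form. Suppose $W\in W^{2,p}_{\rm loc}\cap C(R)$ with $p>2$ vanishes on $\partial R$ and is positive somewhere. Then for some $\varepsilon>0$ there is a set of positive measure on which $W$ has a second-order Taylor expansion with $D^2W\le-2\varepsilon I$.

(To see this, note that for small $\varepsilon$ and all small vectors $k$, the function $W+\varepsilon|z|^2-k\cdot z$ has an interior maximum. The maximizers cannot form a null set, because the $W^{1,p}$ map $\nabla W+2\varepsilon z$ sends null sets to null sets. And $W$ is twice differentiable almost everywhere.)

Suppose $\bar U\ne U$, and apply this to $\pm(\bar U-U)$. We obtain a point $z_0$ of some $\Omega_P$ at which $\bar U$ has a second-order expansion. With $H=D^2\bar U(z_0)-I$ and $A=DG_P-I$, either
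$$H\le A-2\varepsilon I\qquad\text{or}\qquad H\ge A+2\varepsilon I.$$

Choose sites $k_n$ whose positions tend to $z_0$. For $x\in\mathbb Z^2$ set
$$v(x)=u(k_n+x)-u(k_n)-\lfloor n\nabla\bar U(z_0)\rfloor\cdot x-Q(x).$$
Fix a small $r>0$, put $L=rn$, and take $n$ large. Then $v(0)=0$, and for $|x|\le L+1$,
$$\Delta v(x)\le1,\qquad |v(x)-\tfrac12x^{\mathsf T}Hx|\le\varepsilon L^2/4 .$$

*Case $H\le A-2\varepsilon I$.* By $(*)$, there is a function $g$ witnessing that $A$ is integer superharmonic, and we may take $g(0)=0$. For large $n$ we have $g-1\ge v$ on the outer boundary of $\{|x|\le L\}$. Lemma 4 gives $v(0)\le-1$, a contradiction.

*Case $H\ge A+2\varepsilon I$.* Put $A'=A+\varepsilon I$ and $q(x)=\frac12x^{\mathsf T}A'x$. Fix a large $n$ and define
$$g(x)=\min_{y\in\mathbb Z^2,\ |x-y|\le L}\Big(v(x-y)+\lfloor A'y\rfloor\cdot(x-y)+\lfloor q(y)\rfloor\Big).$$
The expression being minimized equals $q(x)+(v-q)(x-y)+O(L)$. So $g-q$ is bounded.

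The expression is at most $q(x)$ when $y=x$. It is at least $q(x)+\varepsilon L^2/4-O(L)$ when $|x-y|>L-1$. Hence a minimizing $y$ has $|x-y|\le L-1$, and it is also a competitor at every neighbour of $x$. Therefore $\Delta g(x)\le\Delta v(x-y)\le1$. So $A+\varepsilon I$ is integer superharmonic, contradicting $(*)$. ∎

**Proof of Corollary 3.** Here $\lambda=s=1$ and $t=0$. Apply the Stokes identity for the first quadrant to $\theta=p_1dy-p_2dx$. The boundary integral is $2(1+\rho)$. The graphs contribute $\int_{[0,1]^2}\Delta U$, which is the limiting mean height. An exceptional tile of size $\gamma$ contributes $\gamma^2/2$, and so does its mirror image.

A bridge with $g=(0,1)$ and parameter $s$ produces an exceptional tile of size $(1-\ell)s$. Its exceptional arc is replaced by that of a hexagon of size $\ell s$ and that of a bridge with parameter $\nu s$. Repeated splitting of one arc of a hexagon of size $\gamma$ produces tiles whose squared sizes sum to $\frac49\gamma^2/(1-\frac29)=\frac47\gamma^2$.

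The exceptional tiles therefore contribute
$$\frac{(1-\ell)^2+\frac47\ell^2}{1-\nu^2}=\frac{1+\rho}2+\frac1{14(1+\rho)} .$$
Subtracting this from $2(1+\rho)$ gives the mean height.

Next apply the same identity to $\varphi\,(p_1dx+p_2dy)$. It shows that the derivative of $U$ along the $x$-axis equals the value of $p_1$ on the boundary chain, which is $x+(x-1+\rho)_+$. Integrating over $[0,1]$ gives $U(0)=-(1+\rho^2)/2$. Finally, $n^2\sim N^2/4$. ∎

## 5. From the limit to individual sites

Weak convergence alone would allow defects inside $K$. We now exclude them in the two cases of Theorem 2. The upper bounds in that theorem already follow from Theorem 1, since $\Delta U>2$ almost everywhere outside $K$.

### 5.1. The band

Let $\lambda>\tau$, and put $v(j,k)=u(j,k)+k(N+1-k)$. Then $\Delta v=e-2\le1$ on $\Lambda$, and $v\ge0$ on $\partial\Lambda$.

We first show that $v\ge0$. If $v$ had a negative minimum, the highest of the rightmost minimizers would have two neighbours with larger values. There $\Delta v\ge2$, which is impossible.

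Let $[j_1,j_2]$ be the range of columns lying in $K$. On $K$ we have $U=y^2-1$, so Theorem 1 gives $v=o(N^2)$ on these columns. Fix a small $\varepsilon>0$, put $d=\lfloor\varepsilon N\rfloor$, and let
$$\psi(j,k)=T\big((j_1+d-j)_+\big)+T\big((j-j_2+d)_+\big).$$
Then $\Delta\psi\le1$. For large $N$ we have $\psi\ge v$ on columns $j_1$ and $j_2$, and on rows $0$ and $N+1$.

By Lemma 4, $v\le0$ on all columns from $j_1+d$ to $j_2-d$. So $v=0$ on these columns, and $e=2$ on all of them except possibly the first and last. This proves Theorem 2(b).

### 5.2. Even squares

Translate so that $\Lambda=\{-m,\dots,m-1\}^2$. Put $v=u-Q-u(0,0)$. Then $v$ has all the symmetries of $\Lambda$, and $\Delta v=e-2\le1$ and $v(0,0)=0$.

Part (a) of the next lemma is essentially [Ka, Propositions 3.4 and 3.5]. We give a different proof.

**Lemma 10.**

*(a) For $0\le y<x\le m$ we have $v(x,y+1)\le v(x,y)$. For $0\le x<m$ we have $v(x+1,x)\le v(x,x)$. In particular, $v(x,x)$ is nonincreasing for $0\le x\le m$.*

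*(b) For $0\le y<m$ we have $u(x,y)\le u(x,y+1)$.*

*Proof.* (a) For $0\le y\le x\le m$ put $\psi(x,y)=\min_{0\le j\le y}v(x,j)$, and extend $\psi$ by symmetry. Then $\psi\le v$, with equality on $\partial\Lambda$. We show that $\Delta\psi\le1$ on $\Lambda$. Lemma 4 then gives $\psi=v$.

First let $y<x$, and let $j$ attain the minimum. Then $\psi(x\pm1,y)\le v(x\pm1,j)$. Also $\psi(x,y\pm1)\le v(x,j\pm1)$. This is clear if $j=y$, and if $j<y$ then $v(x,j)$ lies between the two sides. So $\Delta\psi(x,y)\le\Delta v(x,j)\le1$.

On the diagonal,
$$\Delta\psi(x,x)=2\big[\psi(x+1,x)+\psi(x,x-1)-2\psi(x,x)\big].$$
We show by induction on $x$ that this is at most 0. Since $\psi(x,x-1)\ge\psi(x,x)$, that inequality also gives $\psi(x+1,x)\le\psi(x,x)$.

Suppose $\psi(x,x)=v(x,x)$, as is the case for $x=0$. Then $\Delta\psi(x,x)\le\Delta v(x,x)\le1$, and the left side is even.

Otherwise let $j<x$ be the largest index attaining the minimum $c=\psi(x,x)=\psi(x,x-1)$. Then $v(x,j+1)\ge c+1$ and $v(x,j-1)\ge c$. By induction,
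$$v(x-1,j)\ge\psi(x-1,x-1)\ge\psi(x,x-1)=c.$$
Now $\Delta v(x,j)\le1$ forces $v(x+1,j)\le c$. Hence $\psi(x+1,x)\le c$, and $\Delta\psi(x,x)\le0$.

(b) Use $\psi(x,y)=\min_{y\le j\le m}u(x,j)$ for $0\le y\le m$, extended by reflection. Since $u\le0$ by the maximum principle, for $y<m$ the minimum is attained at some $j<m$. The off-diagonal argument above gives $\Delta\psi(x,y)\le\Delta u(x,j)\le3$. So $\psi=u$ by Lemma 4. ∎

Fix a small $\varepsilon>0$, and put
$$m_1=\lfloor(1-\rho-\varepsilon)m\rfloor,\qquad m_2=\lfloor(1-\rho)m\rfloor,\qquad\beta(x)=T\big((x-m_1)_+\big).$$
Consider the sector
$$F=\{(x,y):0<x<m_2,\ -x\le y\le x-1\}.$$
Its outer boundary lies on the two diagonals and on the column $x=m_2$.

The function $U-|z|^2/2$ is constant on $K$. So by Theorem 1, $v=o(m^2)$ on the part of $\partial F$ in that column, and there $v\le\beta-1$ for large $m$. On the diagonals, $v\le0$ by Lemma 10. Lemma 4 gives $v\le\beta$ on $F$. Thus
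$$v(x,y)\le0\qquad\text{for }0\le y\le x\le m_1.$$

Suppose that $v(k,k)<0$ for some $0<k<m_1$. Then $v(x,x)\le-1$ for all $x\ge k$. The function
$$\beta(x)+(k-x)_+-1$$
has Laplacian at most 1 and dominates $v$ on $\partial F$. So $v(k,0)\le-1$.

By Lemma 10(a) and symmetry, $v\le-1$ on the outer boundary of $\{-k,\dots,k-1\}^2$. Comparison with the constant $-1$ then gives $v(0,0)\le-1$, a contradiction.

Hence $v(x,x)=0$ for $0\le x<m_1$. Lemma 10(a) now gives $v(x,y)\ge0$ for $0\le y\le x<m_1$. Therefore
$$v\equiv0\quad\text{on }\{-m_1,\dots,m_1-1\}^2,\tag{6}$$
and $e\equiv2$ in the interior of this square. This proves Theorem 2(a) for even $N$.

### 5.3. Odd squares

The identity of side $2m+1$ is obtained from that of side $2m$ by inserting a central cross. This relation is due to Dhar, Ruelle, Sen and Verma [DR]. We prove the form we need.

Keep $u$ and $e$ from §5.2. Put $\pi(x)=(|x|-1)_+$ and
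$$u'(x,y)=u(\pi(x),\pi(y)).$$
This function vanishes off $\{-m,\dots,m\}^2$. Let $e'=\Delta u'$ on that square.

Off the axes, $e'$ consists of the four quadrants of $e$. We have $e'(0,0)=0$, and for $0\le x<m$,
$$e'(x+1,0)=e(x,0)-\big(u(x,1)-u(x,0)\big).$$
By Lemma 10, the bracket is 0 or 1. So $e'\le3$ and $e'(x+1,0)\ge e(x,0)-1$.

Suppose $e'$ has a forbidden set $F'$. Unions of forbidden sets are forbidden, so we may take $F'$ to be symmetric. If $F'$ has a site off the axes, delete the axes and close the gaps. Each lost neighbour is replaced by a mirror image, so we obtain a forbidden set for $e$. This is impossible, so $F'$ lies in the axes.

The origin alone is not forbidden. So $F'$ contains a maximal run $\{(x+1,0):x\in J\}$ on the positive axis, of some length $k\ge1$. Let $\chi=1$ if $0\in J$, and $\chi=0$ otherwise. Since $F'$ is forbidden,
$$\sum_{x\in J}e'(x+1,0)\le k-2+\chi.\tag{7}$$

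On the other hand, let $J'\subseteq J$ be nonempty. The union of $J'\times\{0\}$ with its images under the horizontal and vertical reflections of $\Lambda$ is not forbidden for $e$. So some $x\in J'$ satisfies
$$e(x,0)\ge1+\mathbf 1_{x=0}+\#\{\text{neighbours of }x\text{ in }J'\}.$$
Starting from $J$, remove such elements one at a time and sum the inequalities. This gives $\sum_{x\in J}e(x,0)\ge2k-1+\chi$. The sum in (7) is therefore at least $k-1+\chi$, a contradiction.

So $e'$ is recurrent, and it is the identity of side $2m+1$. By (6), it has the stated values $0,1,2$ on a centred square of side $2m_1-O(1)$. This completes the proof of Theorem 2. ∎
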